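\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}

\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ro}{\mathcal{R}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\ov}{\overline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
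\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Motivic decompositions and Hopf algebras]{Motivic decompositions of smooth projective varieties and representations of finite Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C15, 14C25, 14M15, 18M20, 16T05}

\keywords{upper motive, motivic decomposition, $J$-invariant, numerical equivalence, Hopf algebra, Verlinde category, canonical dimension}

\begin{abstract}
Let $X$ be an arbitrary smooth projective geometrically connected variety over a field $k$, and let $p$ be a prime invertible in $k$. We prove that the upper motive of $X$ modulo $p$, viewed as a numerical motive over $k(X)$, is a commutative Hopf algebra $\HH_X$. It coacts on all motives defined over $k$. Its projective comodules classify the motivic summands of products $X\times Z$ that are numerically nontrivial over $k(X)$, and its invariants are the cycles defined over $k$.

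This extends the $J$-invariant, together with the description of motivic decompositions by projective modules, from twisted flag varieties to all such $X$. In particular, we obtain a formula for the canonical $p$-dimension when $k$ is perfect, and we show that over $k(X)$ the upper motive has at most $4^{\dim X}$ indecomposable summands of Euler characteristic prime to $p$. This bound is sharp.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a field $k$, and let $p$ be a prime different from the characteristic of $k$. Consider the indecomposable summand $\Ro_X$ of the motive of $X$ modulo $p$ that carries the fundamental class. Following Karpenko \cite{Ka13}, it is called the upper motive of $X$. It is the motive of a point exactly when $X$ has a zero-cycle of degree prime to $p$.

Suppose first that $X=E/B$, where $E$ is a torsor under a split semisimple group $G$ and $B$ is a Borel subgroup. By a theorem of Petrov, Semenov and Zainoulline \cite{PSZ}, the motive of $X$ is a sum of Tate twists of $\Ro_X$. The Poincar\'e polynomial of $\Ro_X$ and the canonical $p$-dimension of $X$ have the form
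\begin{equation}\label{eq:psz}
P(\Ro_X,t)=\prod_{i=1}^r\frac{1-t^{d_ip^{j_i}}}{1-t^{d_i}},\qquad
\cd_pX=\sum_{i=1}^r d_i(p^{j_i}-1).
\end{equation}
The tuple $(j_1,\ldots,j_r)$ is the $J$-invariant, first defined for quadratic forms by Vishik \cite{Vi05}. Neshitov, Petrov, Semenov and Zainoulline \cite{NPSZ} matched the motivic summands of $E/B$ with projective modules over a Hecke-type algebra. Petrov and Semenov \cite{PS} then explained \eqref{eq:psz} by the coaction of a Hopf quotient of $\CH(G)/p$. Recently Lavrenov, Sechin and Zhykhovich \cite{LSZ} used quotients of Chow groups to define $J$-invariants for all orthogonal Grassmannians.

These constructions rely on the group $G$ and on the cells of its flag varieties. A general variety has neither, and its motive does not split over any field. We show that there is nevertheless a theory of the same shape for every $X$.

Let $K=k(X)$. We work with motives modulo homological equivalence, with coefficients in $\ov\F_p$. For a motive $M$ over $k$, let $\omega(M)$ be the motive $M_K$ taken modulo numerical equivalence. Passing to numerical equivalence discards precisely those indecomposable summands of $M_K$ whose Euler characteristic is divisible by $p$. The summands of the objects $\omega(M)$ form a semisimple tensor category $\NN_X$. Let $\PP_X$ be the category of summands of Tate twists of the motives of $X\times Z$, where $Z$ runs over smooth projective $k$-schemes.

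Theorem~\ref{mainthm}, the principal result of the paper, says that
\[
\HH_X=\omega(\Ro_X)
\]
is a commutative Hopf algebra in $\NN_X$, that the group scheme $\Gamma_X=\operatorname{Spec}\HH_X$ acts on all $\omega(M)$, and that $\omega$ induces an equivalence
\begin{equation}\label{eq:main}
\PP_X/\ker\omega\;\simeq\;\{\text{projective representations of }\Gamma_X\}.
\end{equation}
The multiplicity of $\Ro_X$ in an arbitrary motive $M$ is read off from the action on $\omega(M)$. Moreover, $\Gamma_X$ behaves like a Galois group of the transcendental extension $K/k$: a cycle on $(X\times Z)_K$ is numerically equivalent to a cycle defined over $k$ if and only if it is invariant.

The structure of $\HH_X$ is very restricted. We prove analogues of both formulas \eqref{eq:psz}, the second for perfect $k$ (Theorems~\ref{thm:borel} and~\ref{thm:cd}). They hold literally for all generically split varieties, homogeneous or not. In general we get the sharp bound
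\[
\operatorname{length}\HH_X\le 4^{\dim X},
\]
which involves neither $p$ nor the Betti numbers of $X$.

Some consequences can be stated without motives. Call $X$ \emph{balanced} if the two degrees of every self-correspondence of $X$ are congruent modulo $p$. This is the form of incompressibility that degree formulas provide. For a balanced $X$ of dimension $d$, the intersection form on $\CH(X^n_K)$ has rank at most $4^{nd}$ modulo $p$. A product $X\times Y$ is balanced if and only if $X_{k(Y)}$ and $Y_{k(X)}$ are. This extends a criterion of Karpenko \cite{Ka16} to all varieties. A curve of genus at least $2$ whose Jacobian has complex multiplication over $k$ by an order of discriminant prime to $p$ has a zero-cycle of degree prime to $p$.

The idea of discarding a part of a motive so that cycles behave better comes from Vishik's isotropic motives \cite{Vi22,Vi24} and from the Tate traces of De Clercq and Qu\'eguiner-Mathieu \cite{DQ}. The motive of $X$ plays the role of a splitting object in the sense of \cite{BEO}. The main difficulty is the absence of K\"unneth projectors modulo $p$: a simple numerical motive can be spread over several cohomological degrees. We construct a substitute for the weight (Theorem~\ref{thm:weight}) from the results of Coulembier, Etingof and Ostrik \cite{CEO1,CEO2} on tensor categories in characteristic~$p$.

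There are two limitations. Our results give no information on the summands killed by $\omega$. They lift to Chow motives when homologically trivial correspondences are nilpotent, as for twisted flag varieties and generically split varieties, and we make no claim about Chow motives otherwise.

\medskip

Section~\ref{sec:mot} fixes the categories of motives, and Section~\ref{sec:weight} constructs the weight grading. The Hopf algebra is defined in Section~\ref{sec:hopf}. In Section~\ref{sec:rat} we compare rational cycles with invariants, and in Section~\ref{sec:J} we determine the shape of $\HH_X$. The final section contains the proof of \eqref{eq:main}, followed by its consequences and some examples.

\section{Homological and numerical motives}\label{sec:mot}

Here we set up the functor $\omega$ and record the one geometric property of the extension $k(X)/k$ on which the construction rests (Lemma~\ref{lem:spread}).

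\medskip

Put $\Lambda=\ov\F_p$. All tensor categories and tensor functors are symmetric and $\Lambda$-linear. For a smooth projective $k$-scheme $Y$ write $\Ho^*(Y)=\Ho^*_{\text{\'et}}(Y_{\bar k},\F_p)\otimes\Lambda$.

Start with Chow motives over $k$ with coefficients in $\Lambda$, divide by the morphisms that act as zero on $\Ho^*$, and add the images of idempotents. Denote the resulting category by $\MM(k)$. Let $h(Y)$ be the (contravariant) motive of $Y$, let $\one$ be the motive of a point, and let $\LL$ be the Lefschetz motive. For connected $Y$ we have $h(Y)^\vee=h(Y)\otimes\LL^{-\dim Y}$, and $\Hom(h(Y)\otimes\LL^r,h(Z))$ is the image of $\CH^{\dim Y+r}(Y\times Z)\otimes\Lambda$ in cohomology.

The functor $\Ho^*$ is a faithful tensor functor from the rigid category $\MM(k)$ to finite-dimensional graded vector spaces. Hence $\MM(k)$ has finite-dimensional Hom spaces and satisfies the Krull--Schmidt theorem. Nilpotent endomorphisms have trace zero, and the categorical dimension of a motive is its Euler characteristic modulo $p$.

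A morphism $f\colon M\to N$ is numerically trivial if $\operatorname{tr}(gf)=0$ for all $g\colon N\to M$. For cycles this is numerical triviality modulo $p$, tested against cycles defined over the same field. Let $\NN(k)$ be the quotient of $\MM(k)$ by these morphisms. By \cite{AK} (see also \cite[Thm.~2.6]{EO}), $\NN(k)$ is a semisimple abelian tensor category. Its simple objects correspond bijectively to the indecomposable objects of $\MM(k)$ of nonzero dimension, and the other indecomposable objects become zero.

\medskip

From now on $X$ is a smooth projective geometrically connected $k$-variety of dimension $d$, and $K=k(X)$. The \emph{upper motive} $\Ro_X$ is the indecomposable summand of $h(X)$ in $\MM(k)$ with $\Ho^0(\Ro_X)\ne0$. It is unique up to isomorphism. Consider the tensor functor
\[
\omega\colon\MM(k)\longrightarrow\MM(K)\longrightarrow\NN(K).
\]
We often write $\ov M$ and $\ov f$ for $\omega(M)$ and $\omega(f)$, and we call morphisms of the form $\ov f$ \emph{rational}. Let $\NN_X\subset\NN(K)$ be the full subcategory of summands of the objects $\ov M$. Let $\PP_X\subset\MM(k)$ be the full subcategory of summands of the objects $h(X)\otimes M$. Both are closed under duality.

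The diagonal makes $h(X)$ a commutative algebra in $\MM(k)$. Put $A=\ov{h(X)}$. The generic point $x\in X(K)$ gives an algebra homomorphism $\varepsilon\colon A\to\one$, which is usually not rational. Put $A^+=\ker\varepsilon$.

\begin{lem}\label{lem:spread}
For $M,N\in\MM(k)$, every morphism $\ov M\to\ov N$ has the form $(\varepsilon\otimes1)\ov f$ for some $f\colon M\to h(X)\otimes N$.
\end{lem}

\begin{proof}
By duality we may assume that $M=\LL^i$ and $N=h(Z)$. Then $f\mapsto(\varepsilon\otimes1)\ov f$ is induced by the restriction $\CH^i(X\times Z)\to\CH^i(Z_K)$ to the generic fibre, which is surjective.
\end{proof}

\begin{dfn}
A \emph{family} is an $h(X)$-module $Q$ in $\MM(k)$ that is a direct summand of a free module $h(X)\otimes M$. Its \emph{fibre} is $Q_x=\ov Q/A^+\ov Q$. Morphisms of families are $h(X)$-linear, and families are tensored over $h(X)$.
\end{dfn}

\begin{cor}\label{cor:fam}
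The tensor functor $Q\mapsto Q_x$ from families to $\NN_X$ is full and essentially surjective.
\end{cor}

\begin{proof}
On free modules fullness is Lemma~\ref{lem:spread}, and it passes to summands. Essential surjectivity follows because idempotents lift along surjections of finite-dimensional algebras.
\end{proof}

\section{The weight grading}\label{sec:weight}

The goal of this section is to assign to each simple numerical motive a real number that lies between its extreme cohomological degrees and is additive on tensor products (Theorem~\ref{thm:weight}).

\medskip

The Verlinde category $\Ver_p$ is the semisimplification of $\Rep_\Lambda(\Z/p)$. Its simple objects $L_1=\one,L_2,\ldots,L_{p-1}$ are the images of the Jordan blocks, and their Frobenius--Perron dimensions satisfy $1\le\FP L_m\le m$. For odd $p$ the object $L_{p-1}$ is an odd line and $L_m=L_{p-1}\otimes L_{p-m}$. Therefore $\Sym^nL_m=L_{p-1}^{\otimes n}\otimes\bigwedge^nL_{p-m}$ for $n<p$. Computing the exterior powers in $\Rep_\Lambda(\Z/p)$, we get for $2\le m\le p-1$
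\begin{equation}\label{eq:sym}
\Sym^nL_m\ne0\iff n\le p-m,\qquad \FP(\Sym L_m)\le 2^{p-m}.
\end{equation}

Let $\CC$ be a semisimple tensor category over $\Lambda$ of moderate growth, i.e., such that the length of $V^{\otimes n}$ grows at most exponentially for each $V$. By \cite[Thm.~1.1]{CEO1} there is a faithful exact tensor functor
\[
\Phi\colon\CC\longrightarrow\Ver_p.
\]

Suppose that $\CC$ is finitely generated. Then $\GG=\operatorname{Aut}^\otimes(\Phi)$ is an affine group scheme of finite type in $\Ver_p$ with
\[
\OO(\GG)=\bigoplus_{S\text{ simple}}\Phi(S)^\vee\otimes\Phi(S).
\]
It receives a homomorphism from the fundamental group $\pi$ of $\Ver_p$, and $\CC$ is the category of representations of $\GG$ on which $\pi$ acts canonically. Let $\mathfrak n\subset\OO(\GG)$ be the ideal generated by all simple subobjects other than $\one$. It is nilpotent by \eqref{eq:sym} and finite generation, and it defines an ordinary group scheme $\GG_0\subset\GG$. We use three further results of Coulembier, Etingof and Ostrik.
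\begin{itemize}
\item[(C1)] The category $\CC$ is the equivariantization of a fusion category under an ordinary affine group scheme $G_+$ of finite type \cite[\S8, Thm.~8.11]{CEO1}.
\item[(C2)] The identity component $\GG_0^\circ$ is diagonalizable \cite[\S\S3.4--3.6]{CEO2}.
\item[(C3)] The objects of $\CC$ remain semisimple on every closed subgroup scheme of $\GG$ that contains the image of $\pi$ \cite[\S3.5]{CEO2}.
\end{itemize}
For $p=2$ we have $\GG=\GG_0$, and (C2), (C3) follow from Nagata's theorem on linearly reductive groups.

\begin{lem}\label{lem:central}
Let $\CC$ be finitely generated, semisimple and of moderate growth. There is a map $\lambda$ from the simple objects of $\CC$ to a lattice such that
\begin{itemize}
\item[(a)] $\lambda(T)=\lambda(S)+\lambda(S')$ whenever $T\subset S\otimes S'$;
\item[(b)] if $\lambda(S)=0$, then $\one\subset S^{\otimes n}$ for some $n\ge1$.
\end{itemize}
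\end{lem}

\begin{proof}
Let $\nu\colon\mathbf G_m\to\GG_0$ be a cocharacter that is central in $\GG_0$. It grades each $\Phi(S)$, and hence grades the algebra $\OO=\OO(\GG)$ by conjugation. We claim that the grading on $\OO$ is trivial.

Let $P\subset\GG$ be the subgroup that preserves the ascending filtrations by $\nu$-degree on all $\Phi(S)$. It contains the images of $\pi$ and $\nu$. By (C3) each step of each filtration has a $P$-stable complement. This complement is $\nu$-stable, so it is the sum of the remaining graded pieces. Thus $P$ preserves the gradings. The same holds for the descending filtrations. The ideals of these two subgroups are generated by $\OO_{>0}$ and $\OO_{<0}$, so $\OO\cdot\OO_{>0}=\OO\cdot\OO_{<0}$. Call this ideal $I$. Comparing degrees, we see that both $\OO_{>0}$ and $\OO_{<0}$ lie in $\OO_{>0}\cdot\OO_{<0}$, so $I=I^2$. Since $\nu$ is central in $\GG_0$, we have $I\subset\mathfrak n$. Hence $I=0$, as claimed.

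It follows that each $\Phi(S)$ is concentrated in a single $\nu$-degree. Let $\lambda(S)$ be the resulting linear form on the lattice of central cocharacters of $\GG_0$. Then (a) holds.

For (b) we first show that some positive tensor power of $S$ has an invertible summand. In a fusion category some positive power of any nonzero object contains $\one$. So by (C1) some $S^{\otimes m}$ with $m\ge1$ contains a nonzero object $V$ of $\Rep G_+\subset\CC$. The top exterior power of $V$ is an invertible quotient of a power of $V$, and hence a summand of a power of $S$.

This summand is given by a character $\chi$ of $\GG$. If $\lambda(S)=0$, then $\chi$ is trivial on all central cocharacters of $\GG_0$. By (C2), $T=(\GG_0^\circ)_{\mathrm{red}}$ is a torus, and the sum of the $\GG_0/\GG_0^\circ$-conjugates of any cocharacter of $T$ is central in $\GG_0$. So $\chi|_T=1$, and $\chi^n|_{\GG_0}=1$ for some $n\ge1$. Then $\chi^n-1\in\mathfrak n$ is nilpotent, and $\chi^{np^r}=1$ for large $r$.
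\end{proof}

We apply this to $\NN(K)$. For a simple $S\in\NN(K)$ let $\widetilde S\in\MM(K)$ be its indecomposable lift. The length of $S^{\otimes n}$ is at most $(\dim_\Lambda\Ho^*(\widetilde S))^n$, so $\NN(K)$ has moderate growth.

\begin{thm}\label{thm:weight}
There is a real-valued function $\wt$ on the simple objects of $\NN(K)$ such that $\wt T=\wt S+\wt S'$ whenever $T\subset S\otimes S'$, and
\[
\min\{i\mid\Ho^i(\widetilde S)\ne0\}\;\le\;\wt S\;\le\;\max\{i\mid\Ho^i(\widetilde S)\ne0\}.
\]
\end{thm}

\begin{proof}
Denote the minimum by $w(S)$. The maximum is then $-w(S^\vee)$. If $T\subset S\otimes S'$, then $\widetilde T$ is a summand of $\widetilde S\otimes\widetilde S'$, so
\begin{equation}\label{eq:super}
w(T)\ge w(S)+w(S').
\end{equation}

The product of the intervals $[w(S),-w(S^\vee)]$ is compact, and additivity is a family of closed conditions on it. So it suffices to treat a finite set $S_1,\ldots,S_r$ of simple objects that is closed under duality. Apply Lemma~\ref{lem:central} to the tensor subcategory they generate. It is enough to find a real linear form $\ell$ with $\ell(\lambda(S_i))\ge w(S_i)$ for all $i$. The upper bounds then follow by duality.

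If there is no such $\ell$, then Farkas' lemma gives integers $a_i\ge0$ with $\sum a_i\lambda(S_i)=0$ and $\sum a_iw(S_i)>0$. Let $T$ be a simple summand of $\bigotimes S_i^{\otimes a_i}$. Then $\lambda(T)=0$, so $\one\subset T^{\otimes n}$ for some $n\ge1$. By \eqref{eq:super} we get $0=w(\one)\ge n\sum a_iw(S_i)>0$, a contradiction.
\end{proof}

We fix such a function and call it the \emph{weight}. Every object of $\NN(K)$ decomposes as $N=\bigoplus_tN_t$ according to weights. Morphisms preserve weights, and weights add under tensor products. We have $\wt\LL=2$. Since $X$ is geometrically connected, the kernel of $x^*\colon h(X)_K\to\one$ has no cohomology in degree $0$. So \emph{the weights of $A^+$ lie in $[1,2d]$}. In particular, the ideal $A^+$ is nilpotent.

\section{The Hopf algebra of a variety}\label{sec:hopf}

We now define a quotient algebra $\HH$ of $A$ and prove that it represents the group of unipotent automorphisms of $\omega$ (Theorem~\ref{thm:hopf}).

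\begin{dfn}
Let $J\subset A^+$ be the sum of the images of all rational morphisms $\ov f\colon\ov M\to A$ with $\varepsilon\ov f=0$. It is an ideal because the multiplication of $A$ is rational. Put
\[
\HH=\HH_X=A/J,
\]
and let $q\colon A\to\HH$ be the projection. We keep the letter $\varepsilon$ for the induced augmentation of $\HH$, and write $\HH^+$ for its kernel.
\end{dfn}

\begin{lem}\label{lem:J}
If a morphism of families $\varphi\colon Q\to h(X)\otimes M$ has fibre $\varphi_x=0$, then the image of $\ov\varphi$ lies in $J\otimes\ov M$.
\end{lem}

\begin{proof}
The adjoint morphism $f\colon Q\otimes M^\vee\to h(X)$ satisfies $\varepsilon\ov f=0$.
\end{proof}

Call a family $Q$ \emph{pure} if $Q_x$ has a single weight $t$. As $A^+$ is nilpotent, $\ov Q$ is generated over $A$ by any lift of $Q_x$. So $A^+\ov Q$ has weights greater than $t$, and $Q_x$ is identified with the component of lowest weight of $\ov Q$. Let
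\[
\iota_Q\colon Q_x\longrightarrow\ov Q
\]
be the inclusion of this component. It commutes with morphisms between pure families of the same weight, and with tensor products of pure families.

\begin{dfn}
For a commutative algebra $R$ in $\NN(K)$ let $\Gamma(R)=\Gamma_X(R)$ be the group of those $R$-linear tensor automorphisms $g=(g_M)$ of the functor $M\mapsto R\otimes\ov M$ on $\MM(k)$ that are \emph{unipotent}, i.e., satisfy
\[
(g_M-\id)(R\otimes\ov M_t)\subset R\otimes\ov M_{<t}\qquad\text{for all }M\text{ and }t.
\]
\end{dfn}

The group $\Gamma(R)$ acts on the algebra $R\otimes A$. Hence it acts on the set of algebra homomorphisms $a\colon A\to R$ by $g\cdot a=a\circ g_{h(X)}^{-1}$. Here and below morphisms are extended $R$-linearly without change of notation.

\begin{thm}\label{thm:hopf}
The map $g\mapsto g\cdot\varepsilon$ is a bijection from $\Gamma(R)$ onto the set of algebra homomorphisms $A\to R$ that vanish on $J$. Consequently, $\HH$ is a commutative Hopf algebra with counit $\varepsilon$, and $\Gamma=\operatorname{Spec}\HH$.
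\end{thm}

\begin{proof}
Let $g\in\Gamma(R)$. If $\varepsilon\ov f=0$, then $\varepsilon g_{h(X)}^{-1}\ov f=\varepsilon\ov fg_M^{-1}=0$. So $g\cdot\varepsilon$ vanishes on $J$.

\emph{Injectivity.} Let $Q$ be a pure family and $\varphi\colon Q\to h(X)\otimes M$ a morphism of families. By unipotence $g_Q\iota_Q=\iota_Q$. Since $g$ is natural and respects tensor products,
\[
(g_{h(X)}\otimes_Rg_M)\circ\ov\varphi\,\iota_Q=\ov\varphi\,\iota_Q.
\]
Apply $(g\cdot\varepsilon)\otimes1$ to both sides. As $(\varepsilon\otimes1)\ov\varphi\,\iota_Q=\varphi_x$, this gives
\[
g_M\circ\varphi_x=((g\cdot\varepsilon)\otimes1)\circ\ov\varphi\,\iota_Q.
\]
By Corollary~\ref{cor:fam} each inclusion $\ov M_t\subset\ov M$ has the form $\varphi_x$. So $g$ is determined by $g\cdot\varepsilon$.

\emph{Surjectivity.} It suffices to construct $\rho\in\Gamma(\HH)$ with $\rho\cdot\varepsilon=q$. For each $M$ and $t$ choose a pair $(Q,\varphi)$ such that $\varphi_x$ is the inclusion of $\ov M_t$. Define $\rho_M\colon\ov M\to\HH\otimes\ov M$ on $\ov M_t$ by
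\begin{equation}\label{eq:rho}
\rho_M\circ\varphi_x=(q\otimes1)\circ\ov\varphi\,\iota_Q.
\end{equation}
Then \eqref{eq:rho} holds for every pair $(Q',\varphi')$ with $Q'$ pure of weight $t$. Indeed, by Corollary~\ref{cor:fam} we have $\varphi'_x=\varphi_x\psi_x$ for some $\psi\colon Q'\to Q$. By Lemma~\ref{lem:J}, $(q\otimes1)\ov{\varphi'}=(q\otimes1)\ov\varphi\,\ov\psi$. It remains to use $\ov\psi\,\iota_{Q'}=\iota_Q\psi_x$.

For $f\colon M\to M'$, formula \eqref{eq:rho} applied to $(1\otimes f)\varphi$ shows that $\rho$ is natural. Applied to $\varphi\otimes_{h(X)}\varphi'$, it shows that $\rho$ respects tensor products, because $q$ is multiplicative. Applied to the identity of $h(X)$, it gives $\rho_{\one}=\id$. Finally, $(\varepsilon\otimes1)\rho_M=\id$ and $\HH^+$ has positive weights. So $\rho$ is unipotent and, in particular, invertible. Thus $\rho\in\Gamma(\HH)$.

The equality $\rho\cdot\varepsilon=q$ means that the composite
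\[
A\xrightarrow{\;\rho_{h(X)}\;}\HH\otimes A\xrightarrow{\;1\otimes q\;}\HH\otimes\HH\longrightarrow\HH
\]
equals $\varepsilon$. This is clear on $A_0=\one$. For $t>0$ take $M=h(X)$ and the pair $(Q,\varphi)$ chosen for $A_t$, and let $m$ be the multiplication of $h(X)$. By \eqref{eq:rho} the restriction of the composite to $A_t$ is $q\circ\ov{m\varphi}\circ\iota_Q$. The fibre of $m\varphi\colon Q\to h(X)$ is $\varepsilon\varphi_x=0$. So this restriction is zero by Lemma~\ref{lem:J}.
\end{proof}

\begin{rem}
The Hopf algebra does not depend on the choice of $\wt$. Indeed, $\rho$ is determined by \eqref{eq:rho} for families with a simple fibre, and for these $\iota_Q$ is the only section of $\ov Q\to Q_x$. The definition of $\Gamma$ also shows that $\HH_X$ depends only on the extension $K/k$.
\end{rem}

\section{Rational cycles and projective representations}\label{sec:rat}

This section shows that on $\PP_X$ a morphism is rational if and only if it is equivariant (Theorem~\ref{thm:descent}), and draws the consequences for direct sum decompositions.

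\medskip

Let $\Rep\Gamma$ be the category of objects of $\NN_X$ with an action of $\Gamma$. By construction $\omega$ is a tensor functor $\MM(k)\to\Rep\Gamma$. The ideal $J$ is a subrepresentation of $A$. The projection $q$ is dual to the orbit map of $\varepsilon$, so it is equivariant for the regular action on $\HH$.

For $N\in\NN_X$ we let $\Gamma$ act on $\HH\otimes N$ through the first factor. Two standard facts on Hopf algebras hold in any tensor category (see e.g.\ \cite{Ta}).
\begin{itemize}
\item[(H1)] Composition with $\varepsilon\otimes1$ is a bijection $\Hom_\Gamma(V,\HH\otimes N)\to\Hom(V,N)$. In particular, $\HH\otimes N$ is injective, and every representation embeds in one of this form.
\item[(H2)] Every $\Gamma$-equivariant $\HH$-module $W$ is isomorphic to $\HH\otimes(W/\HH^+W)$. So, by (H1), an equivariant morphism $V\to W$ with image in $\HH^+W$ is zero.
\end{itemize}
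For simple $S$ we have $\End_\Gamma(\HH\otimes S)=\Hom(\HH\otimes S,S)=\Lambda$ by weights. So the representations $\HH\otimes S$ are exactly the indecomposable injective ones. The object $S$ is recovered as the component of lowest weight. In any representation that component is invariant, so every nonzero subrepresentation of $\HH\otimes S$ contains $S$.

\begin{thm}\label{thm:descent}
Let $P\in\PP_X$ and $M\in\MM(k)$. Then $\ov P$ is an injective representation, and the maps
\[
\Hom(M,P)\to\Hom_\Gamma(\ov M,\ov P),\qquad\Hom(P,M)\to\Hom_\Gamma(\ov P,\ov M)
\]
are surjective.
\end{thm}

\begin{proof}
We may assume that $P=h(X)\otimes N$. The quotients of the finite filtration $J^n\otimes\ov N$ of $\ov P$ are equivariant $\HH$-modules. They are injective by (H2), so $\ov P$ is their direct sum and is injective.

By duality it remains to show that every equivariant $\alpha\colon\ov M\to A$ is rational. Suppose that the image of $\alpha$ lies in $J^n$, where $n\ge0$. We shall subtract a rational morphism so that the image lies in $J^{n+1}$. Since $J$ is nilpotent, this finishes the proof.

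As $A$ has finite length, $J$ is the image of a single rational morphism $\ov{f_0}\colon\ov{M_0}\to A$. Let $\mu\colon h(X)\otimes M_0^{\otimes n}\to h(X)$ be the product of the identity and $n$ copies of $f_0$. The image of $\ov\mu$ is $J^n$, and the induced morphism $\ov{M_0}{}^{\otimes n}\to J^n/A^+J^n$ is surjective. Since $\NN_X$ is semisimple, the reduction of $\alpha$ modulo $A^+J^n$ lifts to a morphism $u\colon\ov M\to\ov{M_0}{}^{\otimes n}$, which need not be equivariant. By Lemma~\ref{lem:spread} we have $u=(\varepsilon\otimes1)\ov f$ for some $f\colon M\to h(X)\otimes M_0^{\otimes n}$.

The difference $\alpha-\ov{\mu f}$ is equivariant and has image in $A^+J^n$. By (H2), applied to $W=J^n/J^{n+1}$, its image lies in $J^{n+1}$.
\end{proof}

\begin{cor}\label{cor:PS}
For every simple $S\in\NN_X$ there is an indecomposable $P_S\in\PP_X$ with $\ov{P_S}\simeq\HH\otimes S$. If $S\subset\ov N$, then $P_S$ is a summand of $h(X)\otimes N$. Any indecomposable $M\in\MM(k)$ for which $\HH\otimes S$ is a summand of the representation $\ov M$ is isomorphic to $P_S$. Finally, $\Ro_X\simeq P_{\one}$.
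\end{cor}

\begin{proof}
Let $S\subset\ov N$. By the first paragraph of the preceding proof, $\HH\otimes S$ is a summand of $A\otimes\ov N$. By the theorem, the corresponding primitive idempotent lifts to a primitive idempotent of $h(X)\otimes N$. This defines $P_S$.

Given $M$ as in the statement, lift the inclusion and the projection to morphisms $P_S\to M\to P_S$. The composite is not nilpotent, so it is invertible, and $M\simeq P_S$. In particular, $P_S$ does not depend on $N$.

The motive $(\Ro_X)_K$ contains $\one$, which is the only indecomposable summand of $h(X)_K$ with $\Ho^0\ne0$. So the component of lowest weight of the injective representation $\ov{\Ro_X}$ is $\one$. Hence $\HH$ is a summand of it, and $\Ro_X\simeq P_{\one}$.
\end{proof}

The category $\PP_X$ is closed under duality. So the duals of injective representations are injective, and \emph{injective and projective representations coincide}.

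\begin{dfn}
Let $D=D_X$ be the component of highest weight of $\HH$. For a representation $V$ let $\int_V\colon V\to\HH\otimes V\to D\otimes V$ be the coaction followed by the projection onto $D$.
\end{dfn}

\begin{lem}\label{lem:int}
The object $D$ is invertible, and $\HH^\vee\simeq\HH\otimes D^{-1}$. If $\HH\otimes S$ occurs $m_S$ times as a summand of $V$, then the image of $\int_V$ is isomorphic to $\bigoplus_S(D\otimes S)^{\oplus m_S}$.
\end{lem}

\begin{proof}
The representation $\HH^\vee$ is indecomposable and injective, with lowest component $D^\vee$. So $\HH^\vee\simeq\HH\otimes D^\vee$. Comparing the highest components gives $\one\simeq D\otimes D^\vee$.

For $V=\HH\otimes S$, the morphism $\int_V$ vanishes outside the highest component $D\otimes S$ for reasons of weight. On that component it is given by the antipode, so it is injective there. It remains to show that any $V$ with $\int_V\ne0$ has a nonzero injective summand.

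Choose $f\colon V\to S$ with $S$ simple and $(1\otimes f)\int_V\ne0$. Let $\tilde f\colon V\to\HH\otimes S$ correspond to $f$ under (H1). Then $\int_{\HH\otimes S}\circ\tilde f\ne0$, so the image of $\tilde f$ contains the simple object $D\otimes S$. No proper subrepresentation of $\HH\otimes S$ contains $D\otimes S$, because every nonzero subrepresentation of the dual contains the lowest component. So $\tilde f$ is surjective, and it splits since $\HH\otimes S$ is projective.
\end{proof}

\section{The \texorpdfstring{$J$}{J}-invariant and canonical dimension}\label{sec:J}

We turn to the general forms of the two formulas \eqref{eq:psz}. The first one is Borel's structure theorem for Hopf algebras, with the argument of \cite{MM} carried out in $\Ver_p$.

\medskip

Fix a faithful exact tensor functor $\Phi\colon\NN(K)\to\Ver_p$. Then $\Phi(\HH)$ is a commutative Hopf algebra graded by weight. Let $\operatorname{gr}\Phi(\HH)$ be the graded Hopf algebra associated with the powers of its augmentation ideal. As an object graded by weight it is isomorphic to $\Phi(\HH)$.

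\begin{thm}\label{thm:borel}
There is an isomorphism
\[
\operatorname{gr}\Phi(\HH_X)\simeq\bigotimes_{i=1}^r\Lambda[x_i]/(x_i^{p^{j_i}})\otimes\bigotimes_{l=1}^s\Sym(L_{m_l}),\qquad j_i\ge1,\quad 2\le m_l\le p-1,
\]
where $x_i$ and $L_{m_l}$ are homogeneous of some weights $a_i\ge1$ and $b_l\ge1$. We have
\begin{equation}\label{eq:top}
\wt D_X=\sum_ia_i(p^{j_i}-1)+\sum_lb_l(p-m_l)\le2d.
\end{equation}
If $c\ge1$ is an integer such that $\Ho^i(X)=0$ for $0<i<c$, then
\[
\operatorname{length}\HH_X\le\FP\Phi(\HH_X)\le2^{\wt(D_X)/c}\le4^{d/c}.
\]
\end{thm}

\begin{proof}
The Hopf algebra $\operatorname{gr}\Phi(\HH)$ is generated by its component $V$ of filtration degree $1$, which is primitive. Write $V=V_0\oplus\bigoplus_lL_{m_l}$, where $V_0$ is an ordinary vector space and each $L_{m_l}\ne\one$ is homogeneous. Since $\Lambda$ is perfect, the kernels of the maps $v\mapsto v^{p^j}$ form a filtration of $V_0$ by graded subspaces. Choose a homogeneous basis $x_i$ adapted to it, and let $j_i$ be minimal with $x_i^{p^{j_i}}=0$. We obtain a surjection of connected graded Hopf algebras from the tensor product in the statement onto $\operatorname{gr}\Phi(\HH)$. Such a morphism is injective as soon as it is injective on primitives.

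The primitive part of the tensor product is the sum of the primitive parts of the factors. In $\Lambda[x_i]/(x_i^{p^{j_i}})$ it is spanned by the $x_i^{p^j}$ with $j<j_i$. In $\Sym(L_m)$ it is $L_m$. Indeed, only degrees $n<p$ occur by \eqref{eq:sym}, and the composite $\Sym^nL_m\to L_m\otimes\Sym^{n-1}L_m\to\Sym^nL_m$ of coproduct and product is multiplication by $n$. The images of the $x_i^{p^j}$ are linearly independent by the choice of the basis. The object $\bigoplus L_{m_l}$ embeds and does not contain $\one$. This proves the isomorphism.

Comparing the highest weights gives \eqref{eq:top}. Under the last hypothesis all $a_i$ and $b_l$ are at least $c$, by Theorem~\ref{thm:weight}. So \eqref{eq:sym} and the inequality $p^j\le2^{p^j-1}$ give
\[
\FP\Phi(\HH)\le2^{\sum(p^{j_i}-1)+\sum(p-m_l)}\le2^{\wt(D)/c}.\qedhere
\]
\end{proof}

We call the data $(j_1,\ldots,j_r;\,m_1,\ldots,m_s)$ the \emph{$J$-invariant} of $X$. For $p=2$ there are no $m_l$.

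\medskip

The canonical $p$-dimension $\cd_pX$ is the least dimension of a closed subvariety $Y\subset X$ such that $Y_K$ has a closed point of degree prime to $p$ \cite[Cor.~4.12]{KM}. Call an object of $\NN_X$ \emph{effective} if it is a summand of $\ov{h(Z)}$ for a smooth projective $k$-scheme $Z$.

\begin{thm}\label{thm:cd}
If $k$ is perfect, then $\cd_pX$ is the least integer $c$ for which $\LL^c\otimes D_X^{-1}$ is effective. In particular, $\wt D_X\le2\cd_pX$, and $D_X\simeq\LL^c$ implies $\cd_pX=c$.
\end{thm}

\begin{proof}
Suppose that $S=\LL^c\otimes D^{-1}$ is a summand of $\ov{h(Z)}$. Put $W=X\times Z$. By Corollary~\ref{cor:PS}, $P_S$ is a summand of $h(W)$. By the same corollary and Lemma~\ref{lem:int},
\[
P_S\otimes\LL^{d-c}\simeq\Ro_X^\vee\otimes\LL^d,
\]
which is a summand of $h(X)$. So there is a morphism $h(W)\otimes\LL^{d-c}\to h(X)$ that is not killed by $\omega$. It is given by a cycle of dimension $c$ on $W\times X$, and some component $C$ of this cycle is numerically nontrivial over $K$. An intersection product with $C_K$ is supported on $C_K$, so $C_K$ has a closed point of degree prime to $p$. The image of $C$ in $X$ shows that $\cd_pX\le c$.

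Conversely, let $Y\subset X$ be a subvariety of dimension $c=\cd_pX$, and let $y\in Y_K$ be a closed point of degree prime to $p$. By minimality $y$ lies over the generic point of $Y$. By Gabber's theorem \cite[X, Thm.~2.1]{ILO} there is a smooth projective variety $Y'$ with a generically finite surjection $Y'\to Y$ of degree prime to $p$. The fibre over $y$ contains a point of degree prime to $p$ over $K$. Its closure in $X\times Y'$ defines a morphism $h(Y')\to h(X)$, and the composite $h(X)\to h(Y')\to h(X)$ is nonzero on $\Ho^0$. Hence $\Ro_X$ is a summand of $h(Y')$, and $D\subset\ov{h(Y')}$. By duality $\LL^c\otimes D^{-1}\subset\ov{h(Y')}$.

The last assertions hold because effective objects have nonnegative weights.
\end{proof}

\section{Applications and examples}\label{sec:app}

We first collect what has been proved.

\begin{thm}\label{mainthm}
Let $X$ be a smooth projective geometrically connected variety over a field $k$ of characteristic different from $p$, and let $K=k(X)$. There is a commutative Hopf algebra $\HH_X$ in $\NN(K)$ such that $\omega$ lifts to a tensor functor from $\MM(k)$ to the representations of $\Gamma_X=\operatorname{Spec}\HH_X$, with the following properties.
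\begin{itemize}
\item[(i)] The image $\omega(\Ro_X)$ of the upper motive is the regular representation $\HH_X$. Its length is at most $4^{\dim X}$. It equals $\one$ if and only if $X$ has a zero-cycle of degree prime to $p$.

\item[(ii)] The functor $\omega$ induces an equivalence of $\PP_X/\ker\omega$ with the category of projective representations of $\Gamma_X$. The indecomposable objects of $\PP_X$ not killed by $\omega$ are the motives $P_S$, one for each simple $S\in\NN_X$. In particular, $K_0(\PP_X/\ker\omega)\simeq K_0(\NN_X)$.

\item[(iii)] For any $M\in\MM(k)$, the multiplicity of $P_S$ in $M$ equals the multiplicity of $D_X\otimes S$ in the image of $\int\colon\omega(M)\to D_X\otimes\omega(M)$. For $S=\LL^i$ this is the multiplicity of $\Ro_X\otimes\LL^i$.

\item[(iv)] Let $Z$ be smooth and projective over $k$. A cycle on $(X\times Z)_K$ is numerically equivalent modulo $p$ to a cycle defined over $k$ if and only if its class is $\Gamma_X$-invariant.
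\end{itemize}
\end{thm}

\begin{proof}
The Hopf algebra is given by Theorem~\ref{thm:hopf}. The first two assertions of (i) follow from Corollary~\ref{cor:PS} and Theorem~\ref{thm:borel}. If $X$ has a zero-cycle of degree prime to $p$, then $\Ro_X=\one$. Conversely, the categorical dimension of $\Ro_X$ is the degree of the restriction of its projector to the diagonal. So it vanishes if $X$ has no such zero-cycle, and then $\HH_X\ne\one$.

Part (ii) follows from Theorem~\ref{thm:descent} and Corollary~\ref{cor:PS}. For (iii), decompose $M$ into indecomposable summands and apply Corollary~\ref{cor:PS} and Lemma~\ref{lem:int}. Part (iv) is Theorem~\ref{thm:descent} for $M=\LL^i$ and $P=h(X\times Z)$.
\end{proof}

A variety is generically split if its Chow motive with coefficients in $\F_p$ becomes a sum of Tate motives over its function field.

\begin{cor}\label{cor:gs}
For every generically split $X$, the Poincar\'e polynomial of the upper Chow motive has the form \eqref{eq:psz}. If $k$ is perfect, so does $\cd_pX$.
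\end{cor}

\begin{proof}
Rost nilpotence holds for $X$ by \cite{VZ}, so the upper Chow motive stays indecomposable modulo homological equivalence. Its endomorphism ring acts on $\Ho^0$ and therefore has residue field $\F_p$. So it stays indecomposable over $\Lambda$ and gives $\Ro_X$. Over $K$ it is a sum of Tate motives, none of which is killed by $\omega$. Thus $\HH_X$ is an ordinary graded Hopf algebra with the same Poincar\'e polynomial. Now apply Theorems~\ref{thm:borel} and~\ref{thm:cd}, with $s=0$ and $a_i=2d_i$.
\end{proof}

\begin{ex}
For $X=E/B$ the corollary recovers the shape of the formulas of \cite{PSZ}, and Theorem~\ref{mainthm}(ii) is the counterpart of the results of \cite{NPSZ,PS} for Chow groups modulo $p$. Let now $X$ be any twisted flag variety of inner type. By \cite{Ka13} the motive of $X_K$ is a sum of Tate motives and of indecomposable motives of rank divisible by $p$. So $\HH_X$ is again an ordinary graded Hopf algebra. Its underlying space is the Tate trace \cite{DQ} of $(\Ro_X)_K$.
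\end{ex}

For $\alpha\in\CH_d(X\times X)$ let $\mult\alpha$ be its degree over the first factor, and let $\alpha^t$ be its transpose. Thus $X$ is balanced if $\mult\alpha\equiv\mult\alpha^t\pmod p$ for all $\alpha$. A balanced variety is $p$-incompressible, i.e., $\cd_pX=d$. For instance, a smooth hypersurface of degree $p$ in $\mathbb P^{p^n}$, $n\ge1$, with no zero-cycle of degree prime to $p$ is balanced, by the degree formula of \cite{Me}.

\begin{cor}\label{cor:bal}
The following conditions are equivalent:
\begin{itemize}
\item[(a)] $X$ is balanced;
\item[(b)] $\wt D_X=2d$;
\item[(c)] $q\colon\omega(h(X))\to\HH_X$ is an isomorphism.
\end{itemize}
If they hold, then for every $n$ the intersection form on $\CH(X_K^n)/p$ has rank at most $4^{nd}$. The rank is at most $2^{nd}$ if, in addition, $\Ho^1(X)=0$.
\end{cor}

\begin{proof}
The two multiplicities give the actions of $\End h(X)$ on $\Ho^0$ and $\Ho^{2d}$. Since $\End\Ro_X$ is local, these characters agree if and only if $\Ho^{2d}(\Ro_X)\ne0$. The only indecomposable summand of $h(X)_K$ with $\Ho^{2d}\ne0$ is $\LL^d$. So (a) holds if and only if $\LL^d\subset\HH$, which is (b).

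The injective representation $A$ has the form $\HH\otimes N$ for some $N\in\NN_X$. Under (b) the object $N$ has weight $0$, so $N=\one$ and (c) holds. Conversely, (c) gives $\LL^d\subset\HH$.

The rank in question is the number of Tate summands of $A^{\otimes n}$. It is at most $(\FP\Phi(\HH))^n$, and Theorem~\ref{thm:borel} applies.
\end{proof}

So, over its function field, a balanced variety has the same numerical motive, as an algebra, as a finite group scheme.

\begin{cor}\label{cor:prod}
Let $X$ and $Y$ be smooth projective geometrically connected varieties. Then
\[
\wt D_{X\times Y}\ge\wt D_{X_{k(Y)}}+\wt D_{Y_{k(X)}}.
\]
The product $X\times Y$ is balanced if and only if $X_{k(Y)}$ and $Y_{k(X)}$ are balanced.
\end{cor}

\begin{proof}
Let $\Gamma$, $\Gamma_1$, $\Gamma_2$ be the group schemes of $X\times Y$, $X_{k(Y)}$, $Y_{k(X)}$, and let $\HH$, $\HH_1$, $\HH_2$ be their Hopf algebras. All three lie in $\NN(k(X\times Y))$. Restricting automorphisms to motives defined over $k$ gives homomorphisms $\Gamma_i\to\Gamma$. Let $\varepsilon_X$ and $\varepsilon_Y$ be the augmentations given by the generic points of $X$ and $Y$. As $\varepsilon_X$ is defined over $k(X)$, it is fixed by $\Gamma_2$.

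The product map $\Gamma_1(R)\times\Gamma_2(R)\to\Gamma(R)$ is injective. Indeed, by Theorem~\ref{thm:hopf} the point $g_1g_2\cdot\varepsilon_X=g_1\cdot\varepsilon_X$ determines $g_1$, and then $g_2\cdot\varepsilon_Y$ determines $g_2$. Take $R=\one\oplus N$ with $N^2=0$. We see that $\HH\to\HH_1\otimes\HH_2$ is surjective modulo the square of the augmentation ideal, and hence surjective. This gives the inequality and, by Corollary~\ref{cor:bal}, the `if' part.

Conversely, a self-correspondence of $X_{k(Y)}$ extends to a cycle on $X\times X\times Y$. Its push-forward along the diagonal of $Y$ is a self-correspondence of $X\times Y$ with the same two multiplicities.
\end{proof}

The next example shows that $D_X$ need not be a Tate motive, that Corollary~\ref{cor:prod} fails if `balanced' is replaced by `$p$-incompressible', and that the bound $4^d$ is attained.

\begin{ex}
Let $E$ be a complex elliptic curve whose endomorphism ring $O$ is the ring of integers of an imaginary quadratic field in which $p=\mathfrak p\bar{\mathfrak p}$ splits. Let $k=\mathbb C(s,t)$. View $k(s^{1/p})$ as an $E[\mathfrak p]$-torsor and $k(t^{1/p})$ as an $E[\bar{\mathfrak p}]$-torsor, and let $c_1,c_2\in\Ho^1(k,E)$ be the induced classes. They are nonzero because every $k$-point of a complex elliptic curve is constant. The annihilators in $O$ of $c_1$, $c_2$ and $c_3=c_1+c_2$ are $\mathfrak p$, $\bar{\mathfrak p}$ and $pO$. Let $C_1$, $C_2$, $C_3$ be the corresponding curves of genus one.

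An element of $\bar{\mathfrak p}$ that is congruent to $1$ modulo $\mathfrak p$ gives a map $C_1\to C_1$ of degree divisible by $p$. So $C_1$ is not balanced, and $D_{C_1}$ has weight $1$.

There is a morphism $C_i\to C_j$ if and only if $c_j\in Oc_i$. Hence $(C_1)_{k(C_2)}$ and $(C_2)_{k(C_1)}$ still have period $p$ and are $p$-incompressible. But there are morphisms $C_1\times C_2\to C_3\to C_1\times C_2$, so $\cd_p(C_1\times C_2)=1$.

The curve $C_3$ is balanced over every extension of $k$ over which the annihilator of $c_3$ is $pO$. Indeed, suppose that a correspondence with multiplicities $a$ and $b$ induces $\phi\in O$. Its action on $\operatorname{Pic}^1$ and that of its transpose give $\phi c_3=ac_3$ and $\bar\phi c_3=bc_3$, so $a\equiv b\pmod p$. Now take $d$ such curves with pairwise non-isogenous Jacobians. The function field of a product of some of them does not change the annihilators of the others. By Corollary~\ref{cor:prod} and induction, the product $X$ of all of them is balanced. Over $k(X)$ the motive of each factor is a sum of four summands of rank one, because $O/p=\F_p\times\F_p$. So $\HH_X$ has length $4^d$.
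\end{ex}

In low dimensions the bound applies to the whole motive, whether or not $X$ is balanced.

\begin{cor}\label{cor:low}
Let $X$ be a curve, or a surface with $\Ho^1(X)=0$. Suppose that $X$ has no zero-cycle of degree prime to $p$. Then $\omega(h(X))=\one\oplus V\oplus\LL^d$, where $V$ has length at most $2$. In particular:
\begin{itemize}
\item[(a)] for a curve, the trace form on $\End_k(\operatorname{Jac}X)$ has rank at most $4$ modulo $p$;
\item[(b)] for a surface, the intersection form on $\operatorname{Pic}(X_K)$ has rank at most $2$ modulo~$p$.
\end{itemize}
\end{cor}

\begin{proof}
The point $x$ gives a decomposition $A=\one\oplus V\oplus\LL^d$ with $V$ of weight $d$. Since $\HH\ne\one$, the weight of $D$ is $d$ or $2d$. If it is $2d$, then $A=\HH$ has length at most $4$ by Theorem~\ref{thm:borel} with $c=d$. If it is $d$, then $\HH=\one\oplus D$ and $A\simeq\HH\otimes(\one\oplus N)$ with $D\otimes N\simeq\LL^d$, so $A$ has length $4$.

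The form in (a) factors, up to sign, through the trace form of $\End V$. The rank in (b) is $\dim\Hom(\LL,V)$.
\end{proof}

\begin{ex}
Let $X$ be a curve of genus $g$. Suppose that $\End_k(\operatorname{Jac}X)$ contains, as a unital subring, an order $O$ in a number field of degree $n\ge3$. Suppose also that $p$ divides neither $2g/n$ nor the discriminant of $O$. Then $O\otimes\Lambda=\Lambda^n$, and each of its primitive idempotents has trace $2g/n\ne0$ on $\Ho^1(X)$. So $V$ has length at least $3$, and $X$ has a zero-cycle of degree prime to $p$. The case $n=2g$ is the statement on complex multiplication from the introduction.

At the other extreme, let $p$ be odd, let $\End_k(\operatorname{Jac}X)=\Z$, and suppose that $X$ has no zero-cycle of degree prime to $p$. Then $V$ is simple, of dimension $-2g\equiv-2$, and the proof of Corollary~\ref{cor:low} shows that $\HH_X=\one\oplus V\oplus\LL$. For $g\ge2$ the cohomology ring of $X$ admits no graded Hopf algebra structure. So the passage to numerical equivalence in Theorem~\ref{mainthm} cannot be avoided.
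\end{ex}

\begin{thebibliography}{NPSZ}

\bibitem[AK]{AK} Y.~Andr\'e, B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"{\i}dales}, with an appendix by P.~O'Sullivan, Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof, V.~Ostrik, \emph{New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. 172 (2023).

\bibitem[CEO1]{CEO1} K.~Coulembier, P.~Etingof, V.~Ostrik, \emph{On Frobenius exact symmetric tensor categories}, with an appendix by A.~Kleshchev, Ann. of Math. 197 (2023); arXiv:2107.02372.

\bibitem[CEO2]{CEO2} K.~Coulembier, P.~Etingof, V.~Ostrik, \emph{Asymptotic properties of tensor powers in symmetric tensor categories}, Pure Appl. Math. Q. 20 (2024); arXiv:2301.09804.

\bibitem[DQ]{DQ} C.~De Clercq, A.~Qu\'eguiner-Mathieu, \emph{Higher Tate traces of Chow motives}, arXiv:2302.12311.

\bibitem[EO]{EO} P.~Etingof, V.~Ostrik, \emph{On semisimplification of tensor categories}, in: Representation Theory and Algebraic Geometry, Birkh\"auser, 2022.

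\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[Ka13]{Ka13} N.~Karpenko, \emph{Upper motives of algebraic groups and incompressibility of Severi--Brauer varieties}, J. Reine Angew. Math. 677 (2013).

\bibitem[Ka16]{Ka16} N.~Karpenko, \emph{Incompressibility of products of pseudo-homogeneous varieties}, Canad. Math. Bull. 59 (2016).

\bibitem[KM]{KM} N.~Karpenko, A.~Merkurjev, \emph{Canonical $p$-dimension of algebraic groups}, Adv. Math. 205 (2006).

\bibitem[LSZ]{LSZ} A.~Lavrenov, P.~Sechin, M.~Zhykhovich, \emph{On the quadratic forms from $I^n$ and virtual Pfister neighbours, and their $J$-invariant}, arXiv:2612.37136.

\bibitem[Me]{Me} A.~Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. 565 (2003).

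\bibitem[MM]{MM} J.~Milnor, J.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[NPSZ]{NPSZ} A.~Neshitov, V.~Petrov, N.~Semenov, K.~Zainoulline, \emph{Motivic decompositions of twisted flag varieties and representations of Hecke-type algebras}, Adv. Math. 340 (2018); arXiv:1505.07083.

\bibitem[PS]{PS} V.~Petrov, N.~Semenov, \emph{Hopf-theoretic approach to motives of twisted flag varieties}, Compos. Math. 157 (2021).

\bibitem[PSZ]{PSZ} V.~Petrov, N.~Semenov, K.~Zainoulline, \emph{$J$-invariant of linear algebraic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Ta]{Ta} M.~Takeuchi, \emph{Finite Hopf algebras in braided tensor categories}, J. Pure Appl. Algebra 138 (1999).

\bibitem[Vi05]{Vi05} A.~Vishik, \emph{On the Chow groups of quadratic Grassmannians}, Doc. Math. 10 (2005).

\bibitem[Vi22]{Vi22} A.~Vishik, \emph{Isotropic motives}, J. Inst. Math. Jussieu 21 (2022).

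\bibitem[Vi24]{Vi24} A.~Vishik, \emph{Isotropic and numerical equivalence for Chow groups and Morava K-theories}, Invent. Math. 237 (2024).

\bibitem[VZ]{VZ} A.~Vishik, K.~Zainoulline, \emph{Motivic splitting lemma}, Doc. Math. 13 (2008).

\end{thebibliography}

\end{document}
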